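\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conjecture}[thm]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\p}{\partial}
\newcommand{\bp}{\bar\partial}
\newcommand{\sq}{\sqrt{-1}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}

\title[Quasi-positive second Chern-Ricci curvature]{Compact complex manifolds with quasi-positive second Chern-Ricci curvature}
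\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a compact complex manifold, not assumed K\"ahler, with a Hermitian metric of quasi-positive second Chern-Ricci curvature. We show that $X$ contains an entire curve, and that $X$ is projective and rationally connected unless it carries a nonzero \emph{closed} positive current of bidimension $(1,1)$ which is numerically trivial. This exception does not occur if $X$ has a pluriclosed metric and satisfies the $\p\bp$-lemma.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Positivity of the tangent bundle is expected to produce rational curves. Fano manifolds are rationally connected by Campana \cite{Cam92} and Koll\'ar-Miyaoka-Mori \cite{KMM92}. A manifold whose canonical bundle is not pseudo-effective is uniruled by \cite{BDPP13} if it is projective, and by Ou \cite{Ou25} if it is compact K\"ahler.

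A Hermitian metric $\omega$ has two Chern-Ricci curvatures,
$$\Ric^{(1)}(\omega)=\sq\, g^{k\bar\ell}R_{i\bar jk\bar\ell}\,dz^i\wedge d\bar z^j,\qquad
\Ric^{(2)}(\omega)=\sq\, g^{k\bar\ell}R_{k\bar\ell i\bar j}\,dz^i\wedge d\bar z^j .$$
The second is the case $h=\omega$ of the mean curvature $\tr_\omega R^{(TX,h)}$ of a metric $h$ on $TX$. Yang \cite{Yang20} proved that a compact \emph{K\"ahler} manifold is projective and rationally connected if this mean curvature is quasi-positive, that is, semi-positive on $X$ and positive definite somewhere. Li-Zhang-Zhang \cite{LZZ21} proved the converse. Other characterizations of rational connectedness among K\"ahler manifolds are due to Zhang-Zhang \cite{ZZ25} and Qing-Sun-Zhou \cite{QSZ26}. Outside the K\"ahler class the curvature condition still gives vanishing theorems \cite{Yang20,LZZ21}, and \cite{QSZ26} contains examples and classification results for surfaces. But Yang's conclusion fails there: the standard Hopf surface has $\Ric^{(2)}>0$ and no rational curve.

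Our purpose is to give a form of Yang's theorem which holds on every compact complex manifold. Manifolds are connected, and $\dim X=n\geq1$. An \emph{entire curve} is a nonconstant holomorphic map $\C\to X$. A current of bidimension $(1,1)$ is \emph{numerically trivial} if it vanishes on all smooth $d$-closed $(1,1)$-forms.

\begin{thm}\label{main}
Let $X$ be a compact complex manifold. Suppose that $\tr_\omega R^{(TX,h)}$ is quasi-positive for some Hermitian metrics $\omega$ on $X$ and $h$ on $TX$. Then $X$ contains an entire curve, and exactly one of the following holds.
\begin{enumerate}
\item $X$ is projective and rationally connected, hence simply connected.
\item $X$ carries a nonzero, $d$-closed, numerically trivial, positive current of bidimension $(1,1)$.
\end{enumerate}
\end{thm}

\noindent A K\"ahler form excludes (2), so this contains \cite[Theorem~1.1]{Yang20}. The essential word in (2) is ``$d$-closed''. By Harvey-Lawson \cite{HL83}, every non-K\"ahler manifold has a nonzero numerically trivial positive current, but their theorem only makes it $\p\bp$-closed. On the Hopf surface, an elliptic fibre provides both the entire curve and the current.

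Recall that a Hermitian metric is \emph{pluriclosed} if it is $\p\bp$-closed, and \emph{Hermitian-symplectic} if it is the $(1,1)$-part of a closed real $2$-form.

\begin{cor}\label{cor}
Let $X$ be as in Theorem \ref{main}, for instance a compact Hermitian manifold with quasi-positive second Chern-Ricci curvature. Then $X$ is projective and rationally connected in each of the following cases.
\begin{enumerate}
\item $X$ admits a pluriclosed metric and satisfies the $\p\bp$-lemma.
\item $X$ admits a Hermitian-symplectic metric and $h^{0,2}(X)=h^{2,0}(X)$.
\end{enumerate}
\end{cor}

\noindent These metrics need not be related to $\omega$ or $h$. The Hopf surface is pluriclosed, so the $\p\bp$-lemma cannot be dropped from (1). Streets and Tian \cite{ST10} asked whether every compact Hermitian-symplectic manifold is K\"ahler, and Corollary \ref{cor} answers this in the cases it covers.

The analytic part of the proof uses only the canonical bundle. It gives the following extension of the theorems of \cite{BDPP13,Ou25}, without using them.

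\begin{thm}\label{uniruled}
Let $X$ be a compact complex manifold such that $K_X$ is not pseudo-effective. Then $X$ contains an entire curve. If $X$ carries no current as in Theorem \ref{main}(2), then every point of $X$ lies on a rational curve.
\end{thm}

\noindent In particular, every compact Kobayashi hyperbolic manifold, K\"ahler or not, has pseudo-effective canonical bundle.

We obtain rational curves from a variational problem for holomorphic discs. The closest earlier method is that of Du-Guo-Xie \cite{DGX26} on Fano manifolds, and we share with it the second variation along frames which are unitary on the boundary. Li-Sun-Wang-Zhou \cite{LSWZ26} use disc functionals to produce rational curves in the K\"ahler setting. Without a K\"ahler form, a closed form controls the area of a disc only up to an error at the boundary. We absorb this error by a quantitative version of Poletsky's disc construction (Lemma \ref{discs}) and a scale-invariant estimate for deformations near the boundary (Lemma \ref{section}). Bubbling is handled by a maximum principle (Lemma \ref{maxprinciple}).

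It would be natural to replace ``numerically trivial'' by ``$d$-exact'' in Theorem \ref{main}. By Sullivan's duality \cite{Sul76} this amounts to the following statement. We have not been able to prove it, because our argument needs a taming class of type $(1,1)$.

\begin{conjecture}
If $X$ is as in Theorem \ref{main} and admits a Hermitian-symplectic metric, then $X$ is projective and rationally connected.
\end{conjecture}

\section{Holomorphic discs in Hermitian manifolds}

Let $(X,\omega)$ be a compact Hermitian manifold. We write $dd^c=\sq\p\bp$, $D_r=\{|z|<r\}$, $D=D_1$, and $B(z,t)$ for the disc of centre $z$ and radius $t$. Functions on $\C$ are integrated against Lebesgue measure. The letters $c,C$ denote positive constants which may change from line to line. For a holomorphic map $f:D\to X$ and a real $(1,1)$-form $\theta$, put
$$A(f)=\int_Df^*\omega=2\int_D|f'|^2,\qquad T(f,\theta)=\frac1\pi\int_D\log\frac1{|z|}\,f^*\theta .$$
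Let $\theta$ be closed, let $f_t$ depend holomorphically on $t$, and put $s=\p_tf_t$ and $\theta(s,\bar s)=\theta_{i\bar j}s^i\bar s^j$. Using local potentials of $\theta$ and Jensen's formula, we get
\begin{equation}\label{levi}
\p_t\p_{\bar t}f_t^*\theta=dd^c\big(\theta(s,\bar s)\big),\qquad
\p_t\p_{\bar t}T(f_t,\theta)=\frac1{2\pi}\int_{\p D}\theta(s,\bar s)\,|dz|-\theta(s,\bar s)(0).
\end{equation}

Let $\cD$ be the space of holomorphic maps $f:D\to X$ with $|f'|\in L^4(D)$. They are of class $C^{1/2}$ on $\bar D$. Let $\cD_x=\{f\in\cD: f(0)=x\}$. We use the following standard facts, none of which needs $d\omega=0$.

\begin{enumerate}
\item[(F1)] (Gromov compactness, see \cite{IS00}.) There is $\hbar>0$ such that $|f'(z)|\le C/t$ whenever $f$ is holomorphic of area at most $\hbar$ on $B(z,t)$. Holomorphic maps of finite area extend across isolated points. If $f_k:D\to X$ have bounded area, $f_k(0)=x$, and $f_k(z_k)\not\to x$ for some $z_k\to0$, then $x$ lies on a rational curve.
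\item[(F2)] (\cite{For07}.) Holomorphic discs of class $W^{1,4}$, or of class $C^{1/4}$, form a complex Banach manifold. Its tangent space at $f$ consists of the holomorphic sections of $f^*TX$ of the same class, and $f^*TX$ has a holomorphic frame of that class. In particular $\cD_x$ is a manifold with tangent space $\{s: s(0)=0\}$.
\item[(F3)] (Wiener-Masani factorization, see \cite{BR03}.) A smooth Hermitian holomorphic bundle on a closed disc has a holomorphic frame which is smooth up to the boundary and unitary there.
\end{enumerate}

The following condition will take the place of a K\"ahler metric.

\begin{defn}
We say that $X$ satisfies the \emph{disc inequality} if there are a smooth closed real $(1,1)$-form $\alpha$ and a constant $C$ such that
\begin{equation}\label{S}
\int_D\chi^2f^*\omega\le\int_D\chi^2f^*\alpha+C\int_D\big(|\nabla\chi|^2+|\Delta(\chi^2)|\big)
\end{equation}
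for all holomorphic maps $f:D\to X$ and all $\chi\in C_c^\infty(D,\R)$.
\end{defn}

\noindent The form $\alpha$ need not be positive, and the condition does not depend on $\omega$. We fix a smooth, complex linear, isometric embedding $TX\subset X\times\C^r$, with orthogonal projection $\Pi$.

The next lemma is a version of the construction of Poletsky and Rosay \cite{Pol93,Ros03}, with a bound on the derivative.

\begin{lemma}\label{discs}
Let $\theta$ be a closed real $(1,1)$-form with $\tr_\omega\theta>0$, and let $x\in X$. There is $c>0$ such that for each integer $j\ge0$ there is a holomorphic map $f_j:\{|z|^2<1+2^{-j}\}\to X$ with
$$f_j(0)=x,\qquad |f_j'(z)|\le\frac1{1+2^{-j}-|z|^2},\qquad T(f_j,\theta)\ge cj .$$
\end{lemma}

\begin{proof}
Take charts $\phi_i$ and a subordinate partition of unity $\psi_i$. For $p'$ near $p$ put
$$\ell_p(p')=\sum_i\psi_i(p)\,d\phi_i(p)^{-1}\big(\phi_i(p')-\phi_i(p)\big)\in T_pX .$$
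The map $E(p,\eta)=\ell_p^{-1}(\Pi_p\eta)$ is defined for small $\eta\in\C^r$. It is smooth, it is holomorphic in $\eta$, and $E(p,0)=p$, $\p_\eta E(p,0)=\Pi_p$. Put $Q=-(\p_\eta E|_{T_pX})^{-1}\bp_pE$. This is holomorphic in $\eta$ and vanishes at $\eta=0$. If $f$ is holomorphic, then $E(f,\eta)$ is holomorphic as soon as
\begin{equation}\label{dbar}
\p_{\bar z}\eta=Q(f,\eta)\overline{f'} .
\end{equation}

Start with $f_0\equiv x$ and suppose that $f=f_j$ is given. Let $\delta=2^{-j}$, $y(z)=1+\delta-|z|^2$ and $U=\{y>\delta/4\}$. For an integer $k\ge2$ to be chosen, give continuous maps $U\to\C^r$ the norm $\|\eta\|=\sup_U(y/\delta)^k|\eta|$. The operator
$$K\varphi(z)=\frac1\pi\int_{w\in U}\frac{\varphi(w)}{z-w}\left(\frac{y(w)}{1+\delta-z\bar w}\right)^{2k}$$
solves $\p_{\bar z}K\varphi=\varphi$. Rescale $\{y>0\}$ to the unit disc, substitute $\tau=(z-w)/(1-\bar zw)$, and use $1-|w|^2\le2|1-\bar zw|$. This gives
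$$\|K\varphi\|\le\varepsilon_k\|y\varphi\|,\qquad \varepsilon_k=\frac2\pi\int_D\frac{(1-|\tau|^2)^{k-2}}{|\tau|},$$
and $\varepsilon_k\to0$ as $k\to\infty$. Since $y$ is largest at $0$, the operator $K_0\varphi=K\varphi-K\varphi(0)$ obeys the same bound with $2\varepsilon_k$. For $m=2k/\delta$, the inequality $1+a\le e^a$ gives $\|z^m\|=1$.

Let $v\in\C^r$ be a unit vector and consider the equation
$$\eta=tz^mv+K_0\big(Q(f,\eta)\overline{f'}\big).$$
Since $|f'|\le1/y$ and $|\eta|\le4^k\|\eta\|$, the last term is $C\varepsilon_k$-Lipschitz on a ball $\|\eta\|\le c4^{-k}$, with $c,C$ independent of $j$ and $k$. For large $k$ and $|t|\le t_0(k)$, iteration gives a solution $\eta_t$, holomorphic in $t$, with
$$\eta_t(0)=0,\qquad \|\eta_t\|\le2|t|,\qquad \|\p_t\eta_t-z^mv\|\le C\varepsilon_k .$$
It solves \eqref{dbar}. Thus $g_t=E(f,\eta_t)$ is a holomorphic family with $g_0=f$ and $g_t(0)=x$. On $\p D$ we have $y=\delta$, so $s=\p_tg_t$ satisfies there
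$$\theta(s,\bar s)=\theta_f(\Pi v,\overline{\Pi v})+O(\varepsilon_k+|t|).$$
The sum of $\theta(\Pi v,\overline{\Pi v})$ over an orthonormal basis of $\C^r$ is $\tr_\omega\theta$. Fix $k$ large and then $t_0$ small, independently of $j$. By \eqref{levi}, one of the basis vectors gives $\p_t\p_{\bar t}T(g_t,\theta)\ge c$ for all $|t|\le t_0$. Hence $T(g_t,\theta)\ge T(f,\theta)+ct_0^2$ for some $t$ with $|t|=t_0$.

Finally let $y(z)>\delta/2$. On a disc $B(z,cy(z))\subset U$ the maps $f$ and $g_t$ take values in one chart and differ by at most $C_kt_0\delta/y(z)$. If $t_0$ was chosen small enough, Cauchy's estimate gives
$$|g_t'(z)|\le\frac1y+\frac{C_kt_0\delta}{y^2}\le\frac1{y-\delta/2}.$$
So we can take $f_{j+1}=g_t$ on $\{y>\delta/2\}$.
\end{proof}

\section{An existence theorem for rational curves}

This section is devoted to the following result.

\begin{thm}\label{existence}
Let $X$ be a compact complex manifold which satisfies the disc inequality. If $K_X$ is not pseudo-effective, then every point of $X$ lies on a rational curve.
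\end{thm}

\noindent Write $\rho=\Ric^{(1)}(\omega)$. For $N\ge10$ let $\cC=\{1-1/N<|z|<1\}$. We first show that a disc with large $T(f,\rho)$ has a deformation which is large at the centre and bounded on this collar. The disc may concentrate area arbitrarily close to $\cC$, and we compensate for this with a Blaschke product.

\begin{lemma}\label{section}
Suppose that $f\in\cD$, $A(f)\le MN$ and $\int_\cC|f'|^4\le MN^3$. Then $f^*TX$ has a holomorphic section $s$ of class $W^{1,4}$ with
$$\sup_\cC|s|\le C,\qquad \int_\cC|\nabla s|^4\le CN^3,\qquad |s(0)|^2\ge c\,e^{T(f,\rho)/n},$$
where $c,C$ depend only on $(X,\omega)$ and $M$.
\end{lemma}

\begin{proof}
We may assume that $f$ is holomorphic near $\bar D$. Indeed $f(az)\to f$ in $W^{1,4}$ as $a\uparrow1$. The sections obtained for these maps are bounded in $W^{1,4}(D)$, by the stated bounds and the maximum principle, and we take a weak limit.

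Let $R=1+1/N$. Reflecting in a circle just outside $\p D$ and rounding the fold, we extend $f|_D$ to a smooth map $F:\bar D_R\to X$ with $\int_{|z|>1-1/N}|dF|^4\le CN^3$. Let $\mu_0$ and $\mu$ be the measures on $D_R$ with densities
$$|dF|^2\qquad\text{and}\qquad |dF|^2+N^{-2}|dF|^4\,\mathbf 1_{\{|z|>1-1/N\}},$$
normalized so that $\mu_0=f^*\omega$ on $D$. Their masses are at most $CN$.

The pulled-back Chern connection makes $F^*TX$ a Hermitian holomorphic bundle with curvature $O(|dF|^2)$. Let $e_1,\dots,e_n$ be a frame as in (F3). Jensen's formula gives
$$\log|e_1\wedge\dots\wedge e_n|^2(0)=\frac1\pi\int_{D_R}\log\frac R{|z|}\,F^*\rho\ge T(f,\rho)-C .$$
So one member $e$ of the frame has $|e(0)|^2\ge c\exp(T(f,\rho)/n)$. Since $\Delta\log|e|\ge-C|dF|^2$, we have
$$\log|e(z)|\le C_1\int G(z,w)\,d\mu_0(w),\qquad
G(z,w)=\frac12\log\Big(1+\frac{(R^2-|z|^2)(R^2-|w|^2)}{R^2|z-w|^2}\Big).$$
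Put $S=1+3/N$ and $\cC'=\{1-2/N<|z|<R\}$. For $z\in\cC'$ and $w\in D_R$,
$$P(z,w):=\frac1N\,\mathrm{Re}\,\frac{S^2+z\bar w}{S^2-z\bar w}\ge\frac{c\,(S-|w|)}{N(|z-w|+1/N)^2}.$$
Treating the cases $|z-w|\ge1/N$ and $|z-w|<1/N$ separately, we get $G\le\log^+\frac1{N|z-w|}+CP$. Hence there is a holomorphic function $H$ on $D_R$ with $|H(0)|\le C\mu_0(D_R)/N\le C$ and
\begin{equation}\label{green}
\log|e(z)|\le \mathrm{Re}\,H(z)+C_1\int_0^{1/N}\mu_0(B(z,t))\frac{dt}t,\qquad z\in\cC'.
\end{equation}

For $z\in\cC'$ let $\varrho=\varrho(z)$ be the largest $t\le1/N$ with $\mu(B(z,t))\le\hbar$. At the points $w\in B(z,\varrho/2)$ with $|w|\le1-1/N$, (F1) gives $|dF(w)|\le C/\varrho$. On the rest of this disc, $\int|dF|^4\le\hbar N^2\le\hbar\varrho^{-2}$. By Cauchy-Schwarz, $\mu_0(B(z,t))\le Ct/\varrho$ for $t\le\varrho/2$. So the interval $(0,\varrho)$ contributes at most $C$ to \eqref{green}.

Let $1/m_0=C_1+2/\hbar$. Among the discs centred in $\bar D_R$ with $\mu$-mass $m_0$, choose one of least radius, record its centre, and delete its mass. Repeat this until less than $m_0$ remains. At most $CN$ centres are recorded. As long as $B(z,t)$ retains mass at least $m_0$, the chosen discs have radius at most $t$, and those meeting $B(z,t)$ have their centres within $2t$ of $z$. So for $t>\varrho(z)$ the number of centres within $2t$ of $z$ is at least
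$$\mu(B(z,t))/m_0-1\ \ge\ C_1\mu(B(z,t))+1 .$$
Let $b$ be the product of the factors $S(z-a)/(S^2-\bar az)$ over the centres $a$ with $|a|\ge1-4/N$. Then $|b(0)|\ge c$. On $D_R$ each factor has modulus at most $\min(1,N|z-a|/2)$. Therefore
$$-\log|b(z)|\ge\int_{\varrho(z)}^{1/N}\big(C_1\mu(B(z,t))+1\big)\frac{dt}t,\qquad z\in\cC'.$$

Put $s=b\exp(-H)\,e$. It has the required size at $0$, and $|s|\le CN\varrho\le C$ on $\cC'$. In particular $|s||dF|\le CN$ on $\cC'\cap\{|z|\le1-1/N\}$. Viewed as a map to $\C^r$, it satisfies $|\p_{\bar z}s|\le C|s||dF|$. Take a cutoff $\psi$ supported in $\cC'$, equal to $1$ on $\cC$, with $|\nabla\psi|\le CN$. The Calder\'on-Zygmund inequality for $\psi s$ gives
\[\int_\cC|\nabla s|^4\le C\int_{\cC'}\big(N^4+|s|^4|dF|^4\big)\le CN^3.\qedhere\]
\end{proof}

Fix $N$, and call a subset of $\cD$ \emph{bounded} if $A(f)$ and $\int_\cC|f'|^4$ are bounded on it. By (F1) and the Sobolev embedding, a bounded sequence has a subsequence $f_k$ with a \emph{weak limit} $f\in\cD$ in the following sense. The boundary loops converge in $C^{1/4}$. The maps converge locally uniformly off a finite set $\Sigma\subset D$, at each point of which area at least $\hbar$ concentrates. Thus
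\begin{equation}\label{loss}
A(f)+\hbar\,\#\Sigma\le\liminf A(f_k).
\end{equation}
If $\Sigma=\emptyset$, then $f_k\to f$ in $C^{1/4}(\bar D)$.

\begin{lemma}\label{maxprinciple}
Let $\Phi:\cD_x\to[-\infty,\infty)$ have finite supremum and be $C^2$ near every point where it is finite. Suppose that $\{\Phi\ge\sup\Phi-1\}$ is bounded, and that $\Phi$ is upper semicontinuous along uniformly convergent sequences in this set. Then there is $f\in\cD_x$ with $\Phi(f)\ge\sup\Phi-1$ such that
$$\p_t\p_{\bar t}\Phi(f_t)\le\sup_{\p D}|\p_tf_t|^2\quad\text{at }t=0$$
for every holomorphic family $f_t$ in $\cD_x$ with $f_0=f$.
\end{lemma}

\begin{proof}
A maximizing sequence may bubble. We remove the bubbles by adding finitely many terms which depend only on the boundary loop.

Embed $X$ smoothly in a Euclidean space and write $\|f-g\|$ for the $L^2(\p D)$ distance. At each stage we have an open set $\cW$ in the complex Banach manifold $C^{1/4}(\p D,X)$, a continuous function $\psi:\cW\to[-\infty,0]$, and the functional $\Psi(f)=\Phi(f)+\psi(f|_{\p D})$ on the discs of $\cD_x$ with loop in $\cW$. We require that $\sup\Psi>\sup\Phi-1$, and that $\Psi$ has a maximizing sequence $f_k$ whose weak limit $g$ has its loop in $\cW$. Initially $\cW$ is the whole space and $\psi=0$.

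Suppose that $\Sigma\ne\emptyset$. Consider the restriction map from holomorphic discs of class $C^{1/4}$ to loops. In a frame given by (F2), its differential at $g$ is the inclusion of the holomorphic functions in $C^{1/4}(\p D,\C^n)$. This inclusion is split by the Cauchy projection. So there are an arbitrarily small neighbourhood $\cV$ of $g$, a neighbourhood $\cW'\subset\cW$ of its loop, and a holomorphic map $P$ from $\cW'$ to the unit ball of a Banach space, such that $P^{-1}(0)$ is the set of loops of discs in $\cV$. A disc is determined by its loop. Hence, for a disc $f$ with loop in $\cW'$, we have $P(f|_{\p D})=0$ exactly when $f\in\cV$. We take $\cV$ so small that its members have uniformly bounded derivatives near $\Sigma$. Then $P(f_k|_{\p D})\neq0$ for large $k$.

For $\delta,\eta>0$ define, on discs with loop in $\cW'$,
$$\Psi_\eta(f)=\Psi(f)-\delta\|f-g\|^2+\eta\log|P(f|_{\p D})| .$$
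Fix $\delta$ and let $\eta\to0$. Testing on the $f_k$ shows that $\sup\Psi_\eta\to\sup\Psi$. Let $g_\eta$ be a weak limit of a maximizing sequence for $\Psi_\eta$. The $g_\eta$ form a bounded set, and $\|g_\eta-g\|\to0$. So their loops converge in $C^{1/4}$ to the loop of $g$, and eventually lie in $\cW'$. For fixed $\eta$, $|P|$ is bounded away from zero along the maximizing sequence, so $g_\eta\notin\cV$. Thus every weak limit of the $g_\eta$ equals $g$ and has a nonempty concentration set. By \eqref{loss},
$$A(g_\eta)\ge A(g)+\hbar/2$$
for small $\eta$. We replace $(\cW,\Psi,g)$ by $(\cW',\Psi_\eta,g_\eta)$.

All the areas are bounded, so after a number of steps bounded independently of $\delta$ we reach $\Sigma=\emptyset$. Then the limit $f$ lies in $\cD_x$ and maximizes $\Psi$. Along a family $f_t$, the logarithmic terms are subharmonic in $t$. The sub-mean value inequality shows that $\p_t\p_{\bar t}$ of the sum of the other terms is nonpositive at $t=0$. Each term $\delta\|f_t-g\|^2$ contributes at most $C\delta\sup_{\p D}|\p_tf_t|^2$. It remains to take $\delta$ small.
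\end{proof}

\begin{proof}[Proof of Theorem \ref{existence}]
As $K_X$ is not pseudo-effective, there are a Hermitian metric $\omega$ and a metric on $K_X^{-1}$ whose curvature $\theta$ has $\tr_\omega\theta>0$ \cite[Theorem~4.1]{Yang19}. We use this $\omega$ in \eqref{S}. The form $\theta-\rho$ is $dd^c$-exact, so $|T(f,\theta)-T(f,\rho)|\le C$ for all $f$.

Suppose that no rational curve passes through $x$. Fix a small coordinate ball $U$ about $x$. For $f\in\cD_x$, let $e^{-\lambda(f)}$ be the largest $t\le1$ with $f(D_t)\subset U$. By (F1), for each $a>0$ there is $\lambda_a$ such that $A(f)\le a$ implies $\lambda(f)\le\lambda_a$. Apply this to $f(tz)$: the area of $f|_{D_t}$ exceeds $a$ when $e^{\lambda_a-\lambda(f)}<t\le1$. Hence $\pi T(f,\omega)\ge a(\lambda(f)-\lambda_a)$. Together with Cauchy's estimate this gives, for every $\varepsilon>0$,
\begin{equation}\label{small}
\lambda(f)+\log(1+|f'(0)|^2)\le\varepsilon\,T(f,\omega)+C_\varepsilon,\qquad f\in\cD_x .
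\end{equation}

Let $N=2^j$ with $j$ large. The constants below do not depend on $j$. Choose $\chi\in C_c^\infty(D)$ equal to $1$ on $D\setminus\cC$, with $|\nabla^i\chi|\le CN^i$ for $i\le2$. Put
$$\cE(f)=\frac1N\int_D\chi^2f^*\alpha+\frac2{N^3}\int_\cC|f'|^4 .$$
From \eqref{S} and the inequality $2|f'|^2\le N^2+N^{-2}|f'|^4$ on $\cC$ we get
\begin{equation}\label{coercive}
\frac{A(f)}N+\frac1{N^3}\int_\cC|f'|^4\le\cE(f)+C .
\end{equation}
For suitable constants $c_0,M>0$, the disc $f_j$ of Lemma \ref{discs} satisfies
\begin{equation}\label{test}
T(f_j,\rho)\ge c_0j,\qquad T(f_j,\omega)\le Cj,\qquad \cE(f_j)\le M-1 .
\end{equation}

We claim that
\begin{equation}\label{Talpha}
T(f,\omega)\le2T(f,\alpha)+Cj\qquad\text{if }f\in\cD_x\text{ and }\cE(f)<M .
\end{equation}
Let $\tau=\log(1/|z|)$ and $\lambda=\lambda(f)$. Apply \eqref{S} to a radial function which vanishes for $\tau\le1/2N$, equals $\sqrt\tau$ for $1/N\le\tau\le\lambda+1$, and is constant for $\tau\ge\lambda+2$. It can be chosen so that the last term of \eqref{S} is at most $C\log(N(\lambda+2))$. Replacing its square by $\tau$ changes the other two integrals by $O(1)$. Near $\p D$ this holds because $A(f)\le CN$, and near $0$ because $|f'|\le Ce^\lambda$ for $\tau\ge\lambda+1$. So $T(f,\omega)\le T(f,\alpha)+C(j+\lambda)$, and \eqref{small} gives the claim.

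For a constant $b>0$ define
$$\Phi(f)=T(f,\rho)-b\,T(f,\alpha)+\log(1+|f'(0)|^2)-\frac1{M-\cE(f)}$$
if $\cE(f)<M$, and $\Phi(f)=-\infty$ otherwise. For fixed $j$, the set $\{\cE<M\}$ is bounded by \eqref{coercive}. So $\lambda(f)$, $|f'(0)|$ and $T(f,\omega)$ are bounded on it, and $\sup\Phi<\infty$. Along a uniformly convergent sequence in this set, the first three terms of $\Phi$ converge and $\cE$ is lower semicontinuous. Thus Lemma \ref{maxprinciple} applies. Let $f$ be the disc it provides, and put $V=T(f,\rho)$.

By \eqref{test} and \eqref{Talpha} we can fix $b$, independently of $j$, so that
$$\Phi(f)\ge\Phi(f_j)-1\ge\tfrac34c_0j-2,\qquad b\,T(f,\alpha)\ge\tfrac b2T(f,\omega)-\tfrac14c_0j .$$
Take $\varepsilon=b/16n$ in \eqref{small}. For large $j$ we obtain
\begin{equation}\label{V}
V\ge\frac{c_0j}4+\frac b4T(f,\omega)+\frac1{M-\cE(f)},\qquad (1+|f'(0)|^2)^2\le Ce^{V/2n}.
\end{equation}

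Let $s$ be the section of Lemma \ref{section}. By (F2) there is a holomorphic family $f_t$ in $\cD_x$ with $f_0=f$ and $\p_tf_t|_{t=0}=zs$. All the derivatives below are taken at $t=0$. Since $\p_tf_t'(0)=s(0)$,
$$\p_t\p_{\bar t}\log(1+|f_t'(0)|^2)\ge\frac{|s(0)|^2}{(1+|f'(0)|^2)^2}\ge c\,e^{V/2n}.$$
By \eqref{levi}, $\p_t\p_{\bar t}$ of the first two terms of $\Phi$ is $O(1)$. As $\alpha$ is closed, Stokes' formula and \eqref{levi} give
$$\Big|\p_t\int\chi^2f_t^*\alpha\Big|\le CN\int_\cC|s||f'|\le CN,\qquad
\Big|\p_t\p_{\bar t}\int\chi^2f_t^*\alpha\Big|\le CN^2\int_\cC|s|^2\le CN .$$
For fixed $z$, $f_t'(z)$ is a holomorphic section of $TX$ along $t\mapsto f_t(z)$. On $\cC$ we have $|\nabla_tf_t'|\le C(1+|\nabla s|+|f'|)$, where the last term accounts for the torsion. Hence $\p_t|f_t'|^4$ and $\p_t\p_{\bar t}|f_t'|^4$ are $O(1+|f'|^4+|\nabla s|^4)$ on $\cC$. It follows that $\p_t\cE$ and $\p_t\p_{\bar t}\cE$ are $O(1)$. By \eqref{V}, the last term of $\Phi$ contributes $O(V^3)$. Lemma \ref{maxprinciple} now yields
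$$c\,e^{V/2n}\le CV^3 .$$
Since $V\ge c_0j/4$, this is false for large $j$.
\end{proof}

\section{Proofs of the main theorems}

We now deduce Theorem \ref{uniruled}, Theorem \ref{main} and Corollary \ref{cor}. Call a real $2$-form $\Omega$ \emph{admissible} if its $(1,1)$-part is positive definite and $\Omega=\alpha+d\beta$, with $\alpha$ a closed real $(1,1)$-form and $\beta$ a real $1$-form.

\begin{lemma}\label{duality}
If $X$ carries no current as in Theorem \ref{main}(2), then it has an admissible form.
\end{lemma}

\begin{proof}
This is the argument of \cite{Sul76,HL83}. Suppose that the space of forms $\alpha+d\beta$ misses the open convex cone $\{\Omega:\Omega^{1,1}>0\}$. The Hahn-Banach theorem gives a current which vanishes on the space and is positive on the cone. It is nonzero, closed and numerically trivial. The cone is invariant under adding forms of type $(2,0)+(0,2)$, so the current is positive of bidimension $(1,1)$.
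\end{proof}

Let $\Omega=\sigma+\omega+\bar\sigma$ be admissible, with $\sigma$ of type $(2,0)$. Then $\p\bp\omega=0$. Since $\sigma^k\wedge\bar\sigma^k$ is weakly positive,
\begin{equation}\label{volume}
\Omega^p\ge\omega^p\quad\text{on every complex $p$-plane}.
\end{equation}
So volume is bounded on each connected component of the Barlet space of $X$, and these components are compact (see \cite{CP94}). Admissible forms restrict to submanifolds. They also exist on the blow-up $\pi$ of a smooth centre: add to $\pi^*\Omega$ a small closed $(1,1)$-form which is positive on $\ker d\pi$.

The next proposition uses integration over cycles, as in Varouchas' work on images of K\"ahler spaces \cite{Var89}.

\begin{prop}\label{descent}
Suppose that $X$ has an admissible form. Then $X$ satisfies the disc inequality. If $q:X\dashrightarrow Z$ is a dominant meromorphic map to a compact complex manifold, then so does a smooth modification $Z'$ of $Z$.
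\end{prop}

\begin{proof}
After blowing up $X$, we may assume that $q$ is holomorphic. Let $k=\dim X-\dim Z$. By flattening \cite{Hir75} and resolution, there is a projective modification $\pi:Z'\to Z$, with $Z'$ smooth, over which the general fibres of $q$ extend to an analytic family $(X_z)_{z\in Z'}$ of $k$-cycles of $X$. Their volumes are bounded above and away from zero. For $q=\mathrm{id}$ we take $Z'=X$, and the argument below gives the first assertion.

The form $\alpha^{k+1}$ is $dd^c$-exact near each $X_z$. Indeed, for dimension reasons it equals $d\gamma$ near $X_z$, with $\gamma$ real. Moreover $X_z$ has arbitrarily small neighbourhoods on which coherent cohomology vanishes in degrees greater than $k$ \cite{Dem90}. On such a neighbourhood we remove successively the components of $\gamma$ of type $(p,2k+1-p)$ for $p=0,\dots,k-1$, together with their conjugates. At each step the component is $\bp$-closed, hence equal to some $\bp\nu$, and we subtract $d(\nu+\bar\nu)$. Finally $\gamma^{k,k+1}=\bp\nu$, and $\alpha^{k+1}=\p\bp(\nu-\bar\nu)$.

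Write these local primitives as $\alpha^{k+1}=dd^c\psi_i$. The functions $u_i(z)=\int_{X_z}\psi_i$ are continuous on the members of a finite open cover of $Z'$, and $u_i-u_l$ is pluriharmonic. Patch them by a partition of unity to a continuous function $u$. Then $\alpha'=dd^c(u_i-u)$ is a global smooth closed form on $Z'$.

Let $f:D\to Z'$ be holomorphic, and let $Y\subset D\times X$ be the $(k+1)$-cycle swept out by the $X_{f(z)}$. Then
$$\int_Y\chi^2\alpha^{k+1}=\int_D\chi^2f^*\alpha'+\int_D(u\circ f)\,dd^c(\chi^2).$$
Write $\Omega^{k+1}-\alpha^{k+1}=d\xi$ on $X$. By \eqref{volume} and Stokes' formula,
$$\int_Y\chi^2\omega^{k+1}\le\int_Y\chi^2\alpha^{k+1}+2\Big|\int_Y\chi\,d\chi\wedge\xi\Big| .$$
The $(2k+1)$-form $\xi$ vanishes at the regular points of $Y$ where $Y\to X$ is not an immersion. At the other regular points $\omega$ is a metric on $Y$. So Cauchy-Schwarz bounds the last term by
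$$\frac12\int_Y\chi^2\omega^{k+1}+C\int_Y\sq\,\p\chi\wedge\bp\chi\wedge\omega^k
\le\frac12\int_Y\chi^2\omega^{k+1}+C\int_D|\nabla\chi|^2 .$$
Let $\omega_Z$ be a Hermitian metric on $Z$. Since $\omega\ge c\,q^*\omega_Z$, we have $\int_Y\chi^2\omega^{k+1}\ge c\int_D\chi^2f^*\pi^*\omega_Z$. This proves \eqref{S} with $\pi^*\omega_Z$ on the left and a multiple of $\alpha'$ on the right. As $\pi$ is projective, $\pi^*\omega_Z+\theta>0$ for some closed real $(1,1)$-form $\theta$. Adding $\int\chi^2f^*\theta$ to both sides completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{uniruled}]
The second assertion follows from Lemma \ref{duality}, Proposition \ref{descent} and Theorem \ref{existence}. Suppose that $X$ has no entire curve. By Brody's theorem \cite{Bro78}, $|f'(z)|\le C/(1-|z|)$ for all holomorphic maps $f:D\to X$. Hardy's inequality $\int_D\chi^2(1-|z|)^{-2}\le4\int_D|\nabla\chi|^2$ then gives \eqref{S} with $\alpha=0$. So $X$ contains a rational curve by Theorem \ref{existence}, a contradiction.
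\end{proof}

To pass from uniruledness to rational connectedness we use two theorems of Campana \cite{Cam81} (see also \cite{CP94,Cam04}). Let $X$ be a compact complex manifold whose Barlet space has compact components.
\begin{enumerate}
\item[(C1)] If two general points of $X$ are joined by a connected compact curve, then $X$ is Moishezon.
\item[(C2)] Given countably many compact irreducible covering families of generically irreducible cycles, there is an almost holomorphic fibration $X\dashrightarrow Z$ whose very general fibre is an equivalence class for connection by chains of these cycles.
\end{enumerate}
We also use Chiose's theorem \cite{Chi14} that a manifold in Fujiki's class with a pluriclosed metric is K\"ahler. It implies that \emph{a Moishezon manifold with an admissible form is projective}. By (C1) and \cite{Kol96}, a rationally chain connected manifold with an admissible form is therefore projective and rationally connected.

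\begin{lemma}\label{pencil}
Let $Y$ be a compact complex manifold with an admissible form. Suppose that a surjective holomorphic map $Y\to\PP^1$ has a smooth fibre $F$ which is projective and rationally connected. Then $Y$ is projective and rationally connected.
\end{lemma}

\begin{proof}
It suffices to show that $Y$ is Moishezon. Then $Y$ is projective, its general fibre is rationally connected \cite{Kol96}, and so is $Y$ by Graber-Harris-Starr \cite{GHS03}. We follow an argument of Fujiki \cite{Fuj83}. By Grauert's direct image theorem, a compact manifold fibred over a curve is Moishezon if it has a line bundle which is big on the fibres over some nonempty open set. If $\dim F\le1$ we can take $K_Y^{-1}$, so let $\dim F\ge2$.

We have $H^1(F,\cO)=H^2(F,\cO)=0$. So the line bundle of a smooth, sufficiently ample divisor $H\subset F$ extends to the fibres $F_t$ over a small disc $\Delta$. The very ample linear systems $|H_t|$ form a projective bundle $P^0\to\Delta$. A cycle of $Y$ close to $H$ is irreducible, lies in one fibre $F_t$, and is homologous to $H_t$. Hence it belongs to $|H_t|$. Let $P$ be the normalization of the component of the Barlet space through $H$. It is compact and contains $P^0$ as an open subset. By analytic continuation, each of its members lies in a fibre, which gives a map $P\to\PP^1$.

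Resolve $P$ away from $P^0$. The projective spaces $|H_t|$ are fibres of the Stein factorization of $P\to\PP^1$, and $K_P^{-1}$ is ample on them. So $P$ is Moishezon, and it contains an irreducible compact curve which meets $P^0$ and dominates $\PP^1$. The cycles parametrized by this curve sweep out a divisor of $Y$. For $t$ in a nonempty open set, its restriction to $F_t$ contains a member of $|H_t|$, and so is big. Thus $Y$ is Moishezon.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We first recall from \cite[Theorem~3.1]{Yang20} that
\begin{equation}\label{P}
\text{no invertible subsheaf $L$ of $\Lambda^pT^*X$, $p\ge1$, is pseudo-effective.}
\end{equation}
Here is a short proof. After a conformal change, $\p\bp\omega^{n-1}=0$. Let $\kappa$ be the least eigenvalue of $\tr_\omega R^{(TX,h)}$, let $\theta_L$ be the curvature of a smooth metric on $L$, and let $v$ be the section of $\Lambda^pT^*X\otimes L^{-1}$ given by the inclusion. The Bochner formula gives
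$$\tr_\omega dd^c\log(|v|^2+\varepsilon)\ge\frac{|v|^2}{|v|^2+\varepsilon}\,(p\kappa+\tr_\omega\theta_L).$$
Integrating and letting $\varepsilon\to0$, we get $\int_X\theta_L\wedge\omega^{n-1}<0$. This proves \eqref{P}.

In particular $K_X$ is not pseudo-effective, and $X$ contains an entire curve by Theorem \ref{uniruled}. Alternatives (1) and (2) exclude each other. Suppose that (2) fails, so that $X$ has an admissible form.

Stratify the compact components of the space of $1$-cycles by the geometric genus of their irreducible members. This shows that the rational curves of $X$ form countably many irreducible families with compact analytic closures. The members of these closures are connected unions of rational curves. Apply (C2) to those closures which cover $X$, together with the family of points. We get $q:X\dashrightarrow Z$, and we may take $Z$ smooth. Let $x$ be very general. The fibre $F$ through $x$ is smooth and rationally chain connected, hence projective and rationally connected. Every rational curve through $x$ belongs to a covering family, and so lies in $F$. It remains to show that $Z$ is a point.

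Suppose that $p=\dim Z>0$, and let $Z'\to Z$ be given by Proposition \ref{descent}. The pull-back of $K_{Z'}$ extends to an invertible subsheaf of $\Lambda^pT^*X$. Plurisubharmonic functions extend across codimension two, so this subsheaf would be pseudo-effective if $K_{Z'}$ were. By \eqref{P}, $K_{Z'}$ is not pseudo-effective. By Theorem \ref{existence}, every point of $Z'$ lies on a rational curve. Hence there is a nonconstant map $\PP^1\to Z$ through $q(x)$.

Blow up $X$ away from $F$ to make $q$ holomorphic. Let $Y$ be an embedded resolution of the component of $X\times_Z\PP^1\subset X\times\PP^1$ which contains $F$. It has an admissible form, and $F$ is a smooth fibre of $Y\to\PP^1$. By Lemma \ref{pencil}, $Y$ is projective and rationally connected. So some rational curve in $X$ passes through $x$ and is not contained in $F$, a contradiction.

Therefore $X=F$ is projective and rationally connected. Such a manifold is simply connected \cite{Cam91}.
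\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
A current as in Theorem \ref{main}(2) would be both zero and positive on an admissible form, so it suffices to find such a form.

In case (1), let $\omega_0$ be pluriclosed. The form $\p\omega_0$ is $d$-closed and $\p$-exact, so $\p\omega_0=\p\bp\gamma$ for a $(1,0)$-form $\gamma$. Then $\alpha=\omega_0-\bp\gamma-\p\bar\gamma$ is closed, and $\alpha+d(\gamma+\bar\gamma)$ is admissible.

In case (2), let $\Omega$ be a closed real form with $\Omega^{1,1}>0$. By \eqref{P} we have $h^{2,0}=0$, hence $h^{0,2}=0$ and $\Omega^{0,2}=\bp\gamma$. The form $\Omega-d(\gamma+\bar\gamma)$ is closed and of type $(1,1)$, so $\Omega$ is admissible.
\end{proof}

\end{document}
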